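\documentclass{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{fact}{Fact}
\newtheorem{claim}[thm]{Claim}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\title{Orthogonal path partitions and colourings exist in every digraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every finite digraph and every $k$ there are a partition into directed paths and $k$ disjoint independent sets such that each path $P$ meets $\min\{|P|,k\}$ of the sets. Moreover, one partition serves for both $k$ and $k+1$. We also prove the dual theorem, in which paths and independent sets change roles. This settles the existence problems behind the conjectures of Berge and of Aharoni, Hartman and Hoffman, and gives a common generalization of the theorems of Greene--Kleitman, Greene, Gallai--Milgram and Gallai--Roy.
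\end{abstract}

\section{Introduction}

A path partition of a digraph is orthogonal to a family of $k$ disjoint independent sets if every path $P$ meets $\min\{|P|,k\}$ of the sets. Greene and Kleitman \cite{GK} proved that every transitive acyclic digraph has such a pair, and even that one partition can be used for $k$ and $k+1$. For $k=1$ every digraph has a pair, by the theorem of Gallai and Milgram \cite{GM}. The dual statements are the theorems of Greene \cite{Greene} and of Gallai and Roy \cite{Gallai,Roy}. The search for a common generalization goes back to Linial \cite{Linial81}, who conjectured the two inequalities that orthogonal pairs would imply. Berge \cite{Berge} conjectured that an orthogonal pair always exists and that any partition of minimum $k$-norm can be used in it. Aharoni, Hartman and Hoffman \cite{AHH} made the dual conjecture.

Berge's conjecture is known for $k=1$ \cite{Linial78}, for $k=2$ \cite{BH}, when no path has more than $k+3$ vertices \cite{Herskovics}, for acyclic digraphs \cite{AHH,Cameron} and in some other special cases. The dual conjecture is known for $k=1$, for acyclic digraphs and again in some special cases. Lists of these results can be found in \cite{Hartman} and \cite{SLNL}. In the recent paper \cite{SSL} the independent sets are relaxed to sets that induce acyclic subdigraphs. As far as we know, for $k\geq 3$ it has been open whether every digraph has even one orthogonal pair, and the dual question has been open too.

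Our main result (Theorem \ref{main}) answers both questions affirmatively for every $k$, in the simultaneous form of Greene and Kleitman. Linial's inequalities are immediate consequences. The first half of the theorem extends to locally finite digraphs without infinite paths (Theorem \ref{infinite}). We do not prove the conjectures of \cite{Berge} and \cite{AHH} in full, because the path systems we find need not be optimal.

We borrow some terminology from Joó's work on packing branchings \cite{Joo}. There the packing is controlled through a linkage condition, and an edge is refused when it enters a dangerous set. We also certify our paths by a linkage condition, and we also restrict the ways in which a dangerous set may be entered. Our dangerous sets are subtrees of a depth-first branching, and no theorem of \cite{Joo} is needed. Two ingredients of the proof come from elsewhere. The level functions below are a variant of the dual variables by which the acyclic case was treated in \cite{Frank} and \cite{AHH}. The fixed point argument is modelled on the existence proof for market equilibria of Arrow and Debreu \cite{AD}. The main new step is the rule of Definition \ref{feasible}, which makes the dual variables monotone along the branching without destroying the linkage.

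\section{Notations}

The letter $k$ always denotes a positive integer. The minimum of the empty set is $\infty$.

\subsection{Digraphs}

A digraph $D=(V,A)$ has no loops, but it may have edges in both directions between two vertices. It is finite and nonempty unless we say otherwise. We write $uv$ for an edge from $u$ to $v$. Paths and cycles are directed, a path may consist of a single vertex, and $|P|$ is the number of vertices of the path $P$. A vertex set is \textbf{independent} if it contains both ends of no edge.

A \textbf{branching} is an acyclic digraph in which each vertex has at most one ingoing edge. Let $F$ be a spanning branching of $D$. Its \textbf{roots} are the vertices without an ingoing edge in $F$. If $uv$ is an edge of $F$, then $v$ is a \textbf{child} of $u$ and $u=\boldsymbol{p(v)}$ is the \textbf{parent} of $v$. We denote by $\boldsymbol{T_v}$ the set of vertices reachable from $v$ in $F$, including $v$ itself. An edge $uv$ of $D$ is a \textbf{back edge} if $u\in T_v$. No edge of $F$ is a back edge.

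\subsection{Orthogonality}

A \textbf{path partition} is a set of vertex-disjoint paths covering $V$, and a \textbf{$\boldsymbol{k}$-pack} is a set of at most $k$ vertex-disjoint paths. A \textbf{colouring} is a partition of $V$ into independent sets, and a \textbf{partial $\boldsymbol{k}$-colouring} is a family of $k$ pairwise disjoint, possibly empty, independent sets. In both cases the sets are called \textbf{classes}.

A path partition is \textbf{orthogonal} to a partial $k$-colouring if each of its paths $P$ meets $\min\{|P|,k\}$ classes. A colouring is \textbf{orthogonal} to a $k$-pack if each of its classes $C$ meets $\min\{|C|,k\}$ paths of the pack.

The \textbf{$\boldsymbol{k}$-norm} of a path partition or colouring $\mathcal{X}$ is $|\mathcal{X}|_k=\sum_{X\in\mathcal{X}}\min\{|X|,k\}$. Let $\boldsymbol{\pi_k(D)}$ and $\boldsymbol{\chi_k(D)}$ be the smallest $k$-norm of a path partition and of a colouring, respectively. Let $\boldsymbol{\alpha_k(D)}$ and $\boldsymbol{\lambda_k(D)}$ be the largest number of vertices covered by a partial $k$-colouring and by a $k$-pack, respectively.

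\subsection{Polytopes and fixed points}

The proof of the main result relies on two classical theorems.

\begin{fact}[Hoffman and Kruskal \cite{HK}]\label{integral}
Let $(W,E)$ be a finite bipartite graph and let integers $a(w)\leq b(w)$ be given for $w\in W$. Then every vertex of the polytope
\[
\Big\{z\in\mathbb{R}^{E}:\ z\geq 0,\ \ a(w)\leq\sum_{e\ni w}z(e)\leq b(w)\ \text{ for all } w\in W\Big\}
\]
is integral.
\end{fact}

\begin{fact}[Kakutani \cite{Kakutani}]\label{kakutani}
Let $\Omega$ be a nonempty compact convex subset of a Euclidean space. Suppose that $\Phi$ assigns to each $y\in\Omega$ a nonempty convex set $\Phi(y)\subseteq\Omega$, and that $\{(y,y'):y'\in\Phi(y)\}$ is closed. Then $y\in\Phi(y)$ for some $y\in\Omega$.
\end{fact}

\section{Preparations}

\subsection{Normal branchings}

We call a spanning branching of $D$ \textbf{normal} if deleting the back edges from $D$ leaves an acyclic digraph. It is well known that depth-first search produces one (see \cite{Tarjan}). We recall the argument.

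\begin{prop}\label{normal}
Every digraph has a normal branching.
\end{prop}

\begin{proof}
We grow $F$ edge by edge and keep a stack of visited vertices, which always forms a path of $F$. If the stack is empty, we visit a new vertex, make it a root and put it on the stack. If the top vertex $u$ has an edge $uv$ to an unvisited vertex, we visit $v$, add $uv$ to $F$ and put $v$ on the stack. If $u$ has no such edge, we remove it from the stack. We stop when every vertex has been removed.

Let $uv\in A$ and consider the moment when $u$ is removed. By then $v$ has been visited. If $v$ is still on the stack, then $u\in T_v$ and $uv$ is a back edge. So for every other edge $uv$ the vertex $v$ is removed before $u$, and these edges cannot form a cycle.
\end{proof}

From now on $F$ is a fixed normal branching of $D$, and $\boldsymbol{H}$ is the acyclic digraph obtained from $D$ by deleting the back edges. We write $\boldsymbol{N^-(v)}$ for the set of in-neighbours of $v$ in $H$. Note that $p(v)\in N^-(v)$ whenever $v$ is not a root. All our paths will lie in $H$, but our classes have to be independent in $D$.

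\subsection{The linkage condition}

Let a real number $K\geq 0$ and a function $\mu:V\to[0,\infty)$ be given. For $v\in V$ we define
\begin{equation}\label{top}
\boldsymbol{\tau(v)}=\max\Big\{\mu(v),\ \min\big\{K,\ \mu(v)+1,\ \min_{u\in N^-(v)}\mu(u)\big\}\Big\}.
\end{equation}
The half-open interval $(\mu(v),\tau(v)]$ will be the set of colours available to $v$.

The \textbf{options} of $v$ are the elements of $\boldsymbol{O(v)}=N^-(v)\cup\{v,*\}$, where $*$ is a new symbol. Choosing $u\in N^-(v)$ will mean that $v$ follows $u$ on its path, choosing $v$ that it stays alone, and choosing $*$ that it starts a path which has to meet all colours. An option of $v$ is \textbf{admissible} in the following cases:
\begin{itemize}
\item the option $u\in N^-(v)$, if $\tau(v)\geq\mu(u)$;
\item the option $v$, if $\tau(v)\geq\mu(v)+1$;
\item the option $*$, if $\tau(v)\geq K$.
\end{itemize}
The next statements can be read off from (\ref{top}).

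\begin{obs}\label{basic}
For every $v\in V$:
\begin{enumerate}[label=(\alph*)]
\item $\mu(v)\leq\tau(v)\leq\mu(v)+1$;
\item $\tau(v)\leq\max\{\mu(v),K\}$;
\item if $\tau(v)>\mu(v)$, then $\tau(v)\leq\mu(u)$ for all $u\in N^-(v)$;
\item $v$ has at least one admissible option.
\end{enumerate}
\end{obs}

Let $\boldsymbol{Z}$ be the polytope of nonnegative functions $z$ on $\{(v,o):v\in V,\ o\in O(v)\}$ such that $\sum_{o\in O(v)}z(v,o)=1$ for all $v\in V$. For $z\in Z$, the \textbf{load} of a vertex $u$ and the \textbf{size} of $z$ are
\[
\boldsymbol{d_z(u)}=\sum_{v:\ u\in O(v)}z(v,u)\qquad\text{and}\qquad \boldsymbol{s(z)}=\sum_{v\in V}z(v,*).
\]
Note that $z(u,u)$ contributes to the load of $u$. We call $z\in Z$ a \textbf{linkage} for $(\mu,K)$ if
\begin{enumerate}[label=(L\arabic*)]
\item $z(v,o)>0$ only if $o$ is admissible for $v$,
\item $d_z(u)\leq 1$ for all $u\in V$,
\item $d_z(u)=1$ whenever $\mu(u)>0$.
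\end{enumerate}
We say that $\mu$ is a \textbf{level function of height $\boldsymbol{K}$} if $\mu(v)\leq K$ for all $v\in V$ and $\mu(p(v))\geq\mu(v)$ for every $v$ that is not a root.

\begin{cond}[linkage condition]\label{linkage}
The function $\mu$ is a level function of height $K$, and there is a linkage for $(\mu,K)$.
\end{cond}

\subsection{The statement of the main result}

\begin{thm}\label{main}
Let $D$ be a finite digraph and $k$ a positive integer.
\begin{enumerate}[label=(\roman*)]
\item There is a path partition of $D$ which is orthogonal to a partial $k$-colouring and also to a partial $(k+1)$-colouring.
\item There is a colouring of $D$ which is orthogonal to a $k$-pack and also to a $(k+1)$-pack.
\end{enumerate}
\end{thm}

If a path partition $\mathcal{P}$ is orthogonal to a partial $k$-colouring, then each $P\in\mathcal{P}$ contains at least $\min\{|P|,k\}$ coloured vertices, so $|\mathcal{P}|_k\leq\alpha_k(D)$. The same count works in the dual case. Hence we obtain the following strengthening of the conjectures of \cite{Linial81}.

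\begin{cor}
There are a path partition $\mathcal{P}$ and a colouring $\mathcal{C}$ of $D$ such that $|\mathcal{P}|_j\leq\alpha_j(D)$ and $|\mathcal{C}|_j\leq\lambda_j(D)$ for both $j=k$ and $j=k+1$. In particular, $\pi_k(D)\leq\alpha_k(D)$ and $\chi_k(D)\leq\lambda_k(D)$.
\end{cor}

\begin{thm}\label{infinite}
Theorem \ref{main}(i) remains true, with all paths finite, for every locally finite digraph that contains no forward-infinite and no backward-infinite path.
\end{thm}

In Section \ref{pairs} we show that Condition \ref{linkage} yields orthogonal pairs. In Section \ref{existence} we prove that the condition can always be satisfied, with control over the height or over the size of the linkage. The two theorems are derived in Section \ref{height}.

\subsection{Counterexamples}

In Theorem \ref{main}(i) one cannot replace $k+1$ by $k+2$, as is known already for posets \cite{GK}. Take the paths $a_1a_2a_3$ and $b_1b_2b_3$, add the edge $a_2b_2$ and form the transitive closure. Independent sets have at most two elements, so a partition orthogonal to a partial $1$-colouring has at most two paths. A path through $a_3$ avoids every $b_i$, and a path through $b_1$ avoids every $a_i$. Thus the partition consists of $a_1a_2a_3$ and $b_1b_2b_3$. A partial $3$-colouring orthogonal to it would cover all six vertices. This is impossible, because $a_1,a_2,b_2,b_3$ are pairwise adjacent.

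In a transitive acyclic digraph a path meets each class at most once, so there orthogonality follows from the equality $\pi_k=\alpha_k$ by counting. This argument fails in general. Consider the pentagon with edges $ab,bc,dc,de,ae$, one of the anti-directed odd cycles of \cite{Diperfect}. Here $\pi_1=\alpha_1=2$, and the only partition into two paths is $\{abc,de\}$. Hence no path partition is orthogonal to the maximum independent set $\{a,c\}$.

Finally, some restriction is needed in the infinite case. A partition of the transitive tournament on $\mathbb{N}$ into finite paths has infinitely many members, while its independent sets have at most one element. Furthermore, Theorem \ref{main}(ii) fails under the hypotheses of Theorem \ref{infinite}. Indeed, every colouring of the disjoint union of finite transitive tournaments of all sizes has infinitely many classes, and $k$ finite paths cannot meet them all.

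\section{Orthogonal pairs from linkages}\label{pairs}

Throughout this section $(\mu,K)$ satisfies Condition \ref{linkage}. For a real number $\theta\in(0,K]$, the \textbf{slice} at $\theta$ is
\[
\boldsymbol{C_\theta}=\{v\in V:\ \mu(v)<\theta\leq\tau(v)\}.
\]

\begin{prop}\label{slices}
Every slice is independent in $D$. If $|\theta-\theta'|\geq 1$, then $C_\theta\cap C_{\theta'}=\varnothing$.
\end{prop}

\begin{proof}
Let $v\in C_\theta$. Then $\tau(v)>\mu(v)$, so Observation \ref{basic}(c) gives $\mu(u)\geq\theta$ for all $u\in N^-(v)$. Thus no edge of $H$ has both ends in $C_\theta$.

Now let $vw$ be a back edge with $v\in C_\theta$. Then $v\in T_w\setminus\{w\}$, so $v$ has a parent and $p(v)\in T_w$. Since $\mu$ does not increase along $F$ and $p(v)\in N^-(v)$, we get $\mu(w)\geq\mu(p(v))\geq\theta$. Therefore $w\notin C_\theta$.

The second statement holds because the half-open interval $(\mu(v),\tau(v)]$ has length at most $1$.
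\end{proof}

\begin{prop}\label{rounding}
If there is a linkage of size $s$, then there are $\{0,1\}$-valued linkages of size $\lfloor s\rfloor$ and of size $\lceil s\rceil$.
\end{prop}

\begin{proof}
Form a bipartite graph whose first class is $V$ and whose second class is a disjoint copy of $V\cup\{*\}$, by joining each $v$ to its admissible options. The linkages $z$ with $\lfloor s\rfloor\leq s(z)\leq\lceil s\rceil$ form a polytope as in Fact \ref{integral}. The bounds are $[1,1]$ in the first class, $[1,1]$ at the copy of $u$ if $\mu(u)>0$, $[0,1]$ at the copies of the other vertices, and $[\lfloor s\rfloor,\lceil s\rceil]$ at $*$. This polytope contains a point of size $s$. The size is a linear function, so its minimum and maximum are attained at integral points. Hence they are $\lfloor s\rfloor$ and $\lceil s\rceil$.
\end{proof}

\begin{lem}\label{paths}
If there is a $\{0,1\}$-valued linkage of size $r$, then $H$ contains a set $\mathcal{Q}$ of $r$ vertex-disjoint paths such that
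\begin{enumerate}
\item every path of $\mathcal{Q}$ meets every slice;
\item if $v$ lies on no path of $\mathcal{Q}$, then $(\mu(v),\tau(v)]$ has length $1$ and is contained in $(0,K]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z$ be the linkage and let $f(v)$ be the unique option of $v$ with $z(v,f(v))=1$. By (L1) this option is admissible, and by (L2) every vertex is the value of $f$ at most once. Put $U=\{v:f(v)=v\}$. For $v\in U$ we have $\tau(v)=\mu(v)+1$, and $\tau(v)\leq K$ by Observation \ref{basic}(b). So the vertices of $U$ have the property required in 2.

If $v\notin U$, then $f(v)\notin U$, since each vertex of $U$ is already its own value. Consider the digraph on $V\setminus U$ formed by the edges from $f(v)$ to $v$, where $f(v)\neq *$. Its in-degrees and out-degrees are at most $1$, and it is a subdigraph of the acyclic digraph $H$. Hence it is a union of disjoint paths. Let $\mathcal{Q}$ be the set of these paths. Their first vertices are exactly the vertices with $f(v)=*$, so $|\mathcal{Q}|=r$.

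Let $Q\in\mathcal{Q}$ and $\theta\in(0,K]$. The last vertex of $Q$ has load $0$, so $\mu$ vanishes there by (L3). Thus $Q$ has a first vertex $v$ with $\mu(v)<\theta$. If $Q$ starts at $v$, then $f(v)=*$ and $\tau(v)\geq K\geq\theta$. Otherwise $f(v)$ precedes $v$ on $Q$, and $\tau(v)\geq\mu(f(v))\geq\theta$. In both cases $v\in C_\theta$.
\end{proof}

\section{Dangerous sets and the existence of a linkage}\label{existence}

The following lemma is the heart of the proof.

\begin{lem}\label{key}
Let $0\leq K_0\leq K_1$ and $\rho$ be real numbers. Then there are a number $K\in[K_0,K_1]$, a level function $\mu$ of height $K$ and a linkage $z$ for $(\mu,K)$ such that
\[
s(z)\geq\rho\ \text{ if }K>K_0,\qquad\text{and}\qquad s(z)\leq\rho\ \text{ if }K<K_1 .
\]
\end{lem}

Informally, every vertex gets a price, which goes up when its load exceeds $1$ and goes down when its load is below $1$. The prices need not be monotone along $F$, so we let $\mu(v)$ be the highest price in $T_v$. This may raise $\mu(u)$ at a vertex $u$ that nobody chooses, which would violate (L3). We prevent this by forcing the child responsible for the raise to choose $u$.

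\medskip

Let $R=K_1+1$. For $x\in[0,R]^V$ and $K\in[K_0,K_1]$ we put
\begin{equation}\label{closure}
\mu(v)=\max_{w\in T_v}x(w)=\max\big(\{x(v)\}\cup\{\mu(c):c\text{ is a child of }v\}\big),
\end{equation}
and we define $\tau$ and admissibility from $(\mu,K)$ as before. The functions $\mu$ and $\tau$ depend continuously on $(x,K)$, and $\mu$ does not increase along $F$.

\begin{defn}\label{feasible}
Suppose that $v$ is not a root. The set $T_v$ is \textbf{dangerous} if $\mu(v)>x(p(v))$, and it is \textbf{tight} if $\mu(v)=x(p(v))$. If $v$ is a root, then $T_v$ is neither. An option $o$ of a vertex $v$ is \textbf{feasible} with respect to $(x,K)$ if at least one of the following holds:
\begin{enumerate}[label=(F\arabic*)]
\item $o$ is admissible and $T_v$ is not dangerous;
\item $T_v$ is tight or dangerous, and $o=p(v)$.
\end{enumerate}
\end{defn}

In particular, if $T_v$ is dangerous, then the only feasible option of $v$ is its parent.

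\begin{prop}\label{closed}
For each $(x,K)$, every vertex has a feasible option. For each $v\in V$ and $o\in O(v)$, the pairs $(x,K)$ for which $o$ is feasible for $v$ form a closed set.
\end{prop}

\begin{proof}
If $T_v$ is dangerous, then $p(v)$ is feasible. Otherwise every admissible option is feasible, and there is one by Observation \ref{basic}(d). For fixed $v$ and $o$, each of (F1) and (F2) either never holds or is a conjunction of non-strict inequalities between continuous functions of $(x,K)$. The union of two closed sets is closed.
\end{proof}

Let $\Omega=[0,R]^V\times[K_0,K_1]\times Z$. For $(x,K,z)\in\Omega$, let $\Phi(x,K,z)$ consist of those $(x',K',z')\in\Omega$ for which
\begin{enumerate}
\item for every $u\in V$, the number $x'(u)$ maximizes $t\mapsto t\,(d_z(u)-1)$ on $[0,R]$;
\item $K'$ maximizes $t\mapsto t\,(s(z)-\rho)$ on $[K_0,K_1]$;
\item $z'(v,o)=0$ whenever $o$ is not feasible for $v$ with respect to $(x,K)$.
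\end{enumerate}
Each $\Phi(x,K,z)$ is a product of intervals and simplices, all of them nonempty by Proposition \ref{closed}. So it is nonempty and convex.

We check that the graph of $\Phi$ is closed. Requirements 1 and 2 pass to limits by continuity. For requirement 3, suppose that $(x_n',K_n',z_n')\in\Phi(x_n,K_n,z_n)$, that these two sequences converge to $(x',K',z')$ and $(x,K,z)$, and that $z'(v,o)>0$. Then $z_n'(v,o)>0$ for all large $n$, so $o$ is feasible for $v$ with respect to $(x_n,K_n)$. By Proposition \ref{closed} it is feasible with respect to $(x,K)$.

By Fact \ref{kakutani} there is a point $(x,K,z)\in\Phi(x,K,z)$. We fix it for the rest of the section. Requirement 2 gives the two statements about $s(z)$ in Lemma \ref{key}. By requirement 3, only feasible options have positive value in $z$. Requirement 1 says that for every $u\in V$
\begin{equation}\label{prices}
d_z(u)\geq 1\ \text{ if }x(u)>0,\qquad\text{and}\qquad d_z(u)\leq 1\ \text{ if }x(u)<R.
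\end{equation}

\begin{claim}\label{bounded}
The function $\mu$ is a level function of height $K$, and (L2) holds.
\end{claim}

\begin{proof}
Let $M$ be the largest value of $\mu$, and suppose that $M>K$. Since $H$ is acyclic, there is a vertex $u$ with $\mu(u)=M$ such that $\mu(v)<M$ for every out-neighbour $v$ of $u$ in $H$. The children of $u$ are among these out-neighbours. So (\ref{closure}) gives $x(u)=M>0$, and $d_z(u)\geq 1$ by (\ref{prices}).

On the other hand, $u$ is a feasible option of no vertex. It is not admissible for $u$ itself, because $\tau(u)\leq\max\{\mu(u),K\}=\mu(u)$. It is not admissible for an out-neighbour $v$ of $u$ in $H$, because $\tau(v)\leq\max\{\mu(v),K\}<\mu(u)$. Finally, (F2) does not apply to a child $v$ of $u$, because $\mu(v)<x(u)$. Hence $d_z(u)=0$, a contradiction.

Thus $M\leq K$, and $\mu$ is a level function of height $K$. For every vertex $u$ we now have $x(u)\leq\mu(u)\leq K<R$, so $d_z(u)\leq 1$ by (\ref{prices}).
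\end{proof}

\begin{claim}\label{forced}
If $\mu(u)>x(u)$, then $u$ has a child $c$ such that $\mu(c)=\mu(u)$, $z(c,u)=1$, and $z(v,u)=0$ for every other vertex $v$ with $u\in O(v)$.
\end{claim}

\begin{proof}
By (\ref{closure}) some child $c$ of $u$ has $\mu(c)=\mu(u)>x(u)$. Then $T_c$ is dangerous, so $u$ is the only feasible option of $c$ and $z(c,u)=1$. The rest follows from (L2).
\end{proof}

\begin{claim}\label{islinkage}
Properties (L1) and (L3) hold.
\end{claim}

\begin{proof}
For (L3), let $\mu(u)>0$. If $\mu(u)=x(u)$, then $d_z(u)\geq 1$ by (\ref{prices}). If $\mu(u)>x(u)$, then $d_z(u)\geq 1$ by Claim \ref{forced}. Equality follows from (L2).

For (L1), let $z(v,o)>0$, so that $o$ is feasible for $v$. In case (F1) there is nothing to prove. In case (F2) the option $o$ is the parent $u$ of $v$, and $\mu(v)\geq x(u)$. If $\mu(u)=x(u)$, this gives $\mu(v)\geq\mu(u)$. If $\mu(u)>x(u)$, then $v$ is the child $c$ of Claim \ref{forced}, and $\mu(v)=\mu(u)$. In both cases $\tau(v)\geq\mu(v)\geq\mu(u)$, so $u$ is admissible for $v$.
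\end{proof}

Claims \ref{bounded} and \ref{islinkage} complete the proof of Lemma \ref{key}. \hfill$\blacksquare$

\section{Choosing the height}\label{height}

For the first half of Theorem \ref{main} we prescribe the height to be a half-integer. For the second half we leave the height free and aim at a linkage of half-integer size.

\begin{proof}[Proof of Theorem \ref{main}(i)]
Apply Lemma \ref{key} with $K_0=K_1=k+\frac12$ and $\rho=0$. By Proposition \ref{rounding} there is a $\{0,1\}$-valued linkage for the resulting $(\mu,K)$. Let $\mathcal{Q}$ be given by Lemma \ref{paths}, and extend it to a path partition $\mathcal{P}$ by adding the uncovered vertices as one-vertex paths. By Proposition \ref{slices},
\[
\mathcal{C}=(C_1,C_2,\dots,C_k)\qquad\text{and}\qquad \mathcal{C}'=(C_{1/2},C_{3/2},\dots,C_{k+1/2})
\]
are a partial $k$-colouring and a partial $(k+1)$-colouring of $D$.

Every path of $\mathcal{Q}$ meets all classes of $\mathcal{C}$ and all classes of $\mathcal{C}'$. If $v$ is not covered by $\mathcal{Q}$, then $(\mu(v),\tau(v)]$ is a half-open interval of length $1$ inside $(0,k+\frac12]$. It therefore contains one of $1,\dots,k$ and one of $\frac12,\dots,k+\frac12$. So $v$ lies in a class of $\mathcal{C}$ and in a class of $\mathcal{C}'$. Hence $\mathcal{P}$ is orthogonal to both.
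\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $n=|V|$, and apply Lemma \ref{key} with $K_0=0$, $K_1=n+1$ and $\rho=k+\frac12$. Suppose first that $K=n+1$. Then $s(z)\geq\rho>0$. By Proposition \ref{rounding} and Lemma \ref{paths}, some path meets each of the $n+1$ disjoint slices $C_1,\dots,C_{n+1}$, which is impossible. So $K<K_1$, and consequently $s(z)\leq k+\frac12$.

Let $\mathcal{C}$ be the colouring that consists of the nonempty slices $C_j$ with $j$ an integer, together with a singleton for each vertex outside these slices. A half-open interval of length $1$ contains an integer. Therefore every path system given by Lemma \ref{paths} covers all vertices outside the integer slices.

If $K>0$, then $s(z)=k+\frac12$. Proposition \ref{rounding} and Lemma \ref{paths} give a set of $k$ disjoint paths and a set of $k+1$ disjoint paths. Each integer slice meets all paths of both sets, and each remaining class of $\mathcal{C}$ is a singleton covered by both sets. Thus $\mathcal{C}$ is orthogonal to this $k$-pack and to this $(k+1)$-pack.

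If $K=0$, then there are no slices and all classes of $\mathcal{C}$ are singletons. A $\{0,1\}$-valued linkage of size $\lfloor s(z)\rfloor\leq k$ gives at most $k$ disjoint paths covering $V$. They form both a $k$-pack and a $(k+1)$-pack, and $\mathcal{C}$ is orthogonal to it in both senses.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
By König's infinity lemma, only finitely many paths start at a given vertex and only finitely many end there. Hence each vertex lies on finitely many paths.

For $v\in V$, let $S_v$ be the set of triples $(P,c,c')$ of the following kind: $P$ is a path through $v$, the map $c:V(P)\to\{0,\dots,k\}$ takes $\min\{|P|,k\}$ distinct nonzero values, and the map $c':V(P)\to\{0,\dots,k+1\}$ takes $\min\{|P|,k+1\}$ distinct nonzero values. Here $0$ stands for ``uncoloured''. Each $S_v$ is finite and nonempty, so $\prod_{v\in V}S_v$ is compact. We need a point $((P_v,c_v,c_v'))_{v\in V}$ of this product such that for all $u,v\in V$:
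\begin{enumerate}
\item if $u$ lies on $P_v$, then $(P_u,c_u,c_u')=(P_v,c_v,c_v')$;
\item if $uv\in A$, then $c_u(u)=c_v(v)$ only if both are $0$, and the same holds for $c'$.
\end{enumerate}
Each requirement involves only the coordinates $u$ and $v$, so it defines a closed set. For a finite $W\subseteq V$, Theorem \ref{main}(i) applied to the subdigraph induced by $W$ shows that the requirements with $u,v\in W$ can be met together. By compactness all requirements can be met. The paths $P_v$ then partition $V$, and the maps $v\mapsto c_v(v)$ and $v\mapsto c'_v(v)$ define the two partial colourings.
\end{proof}

\begin{rem*}
Our paths never use back edges, so they can be far from optimal in $D$. For example, if the edges are $ra$, $rb$ and $ar$, and $F$ consists of $ra$ and $rb$, then the Hamiltonian path $arb$ is not available. The conjectures of \cite{Berge} and \cite{AHH}, where an optimal path system is prescribed, therefore remain open. We also do not know whether local finiteness can be dropped from Theorem \ref{infinite}. For posets and a single value of $k$ it can, by a theorem of Aharoni and Korman \cite{AK}.
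\end{rem*}

\end{document}
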